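\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\zz}{\mathbf z}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1:} }

\title[Viscosity-capillarity limits with phase transition]{Zero viscosity-capillarity limits with phase transition:\\ BV solutions and the kinetic relation}
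\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35L65, 35B25, 35B35, 76N10, 76T10}
\keywords{Navier--Stokes--Korteweg system, van der Waals fluid, Phase boundary, Kinetic relation, BV estimate, Zero viscosity-capillarity limit}

\begin{document}

\begin{abstract}
We study the one-dimensional Navier--Stokes--Korteweg (NSK) system with a non-monotone pressure, such as the van der Waals law, a general viscosity $\mu(v)$, and the capillarity $\kappa=\frac14\mu^2v^3$. For small BV perturbations of the liquid-vapor equilibrium, we prove a total variation bound and an $L^1$ stability estimate, both uniform in time and in the vanishing parameter. In particular, no nucleation occurs. As a consequence, the zero viscosity-capillarity limits are BV entropy solutions of the Euler system of mixed type, whose phase boundary obeys the kinetic relation given by traveling waves. If the two phases are genuinely nonlinear, the limit is unique. This justifies the viscosity-capillarity criterion for the Cauchy problem near equilibrium, with no restriction on the formation or the interaction of waves.
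\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We consider an isothermal fluid which can exist both as a liquid and as a vapor. In the Lagrangian mass coordinates, its specific volume $v$ and velocity $u$ solve the Navier--Stokes--Korteweg (NSK) system
\begin{equation}\label{NSK}
\begin{cases}
v_t-u_x=0,\\
u_t+p(v)_x=\nu\big(\mu(v)\frac{u_x}{v}\big)_x+\nu^2\Big(\kappa(v)\big(-\frac{v_{xx}}{v^5}+\frac{5v_x^2}{2v^6}\big)-\frac{\kappa'(v)v_x^2}{2v^5}\Big)_x,
\end{cases}
\end{equation}
where $\nu>0$ is the vanishing parameter. The pressure $p$ and the viscosity $\mu>0$ are smooth near an interval $[v_\ell,v_g]\subset(0,\infty)$ whose end points are the Maxwell states of the liquid and the vapor. That is, with $p_*:=p(v_\ell)$ and $Q(v):=\int_{v_\ell}^v(p_*-p(z))\,dz$,
\begin{equation}\label{Maxwell}
p(v_g)=p_*,\quad Q(v_g)=0,\quad Q>0\ \text{ on }(v_\ell,v_g),\quad p'(v_\ell)<0,\quad p'(v_g)<0.
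\end{equation}
The van der Waals law below the critical temperature is the main example. The capillarity is tied to the viscosity by
\begin{equation}\label{kappa}
\kappa(v)=\tfrac14\,\mu(v)^2v^3,\qquad\text{and we set}\qquad d(v):=\frac{\mu(v)}{2v}.
\end{equation}
Relations of the form $\kappa=c\mu^2v^3$ are used in \cite{CH,EKK,GL}. For $\mu=2v$, the right-hand side of \eqref{NSK}$_2$ is $2\nu u_{xx}-\nu^2v_{xxx}$, as in the model of Slemrod \cite{Sl83,Sl85}.

At $\nu=0$, the system \eqref{NSK} becomes the Euler system
\begin{equation}\label{Euler}
v_t-u_x=0,\qquad u_t+p(v)_x=0,
\end{equation}
which is hyperbolic near $v_\ell$ and $v_g$, but elliptic on a part of $(v_\ell,v_g)$. A slowly moving jump between the two phases is undercompressive, and the entropy inequality does not determine its speed. One more condition, called a kinetic relation, is needed \cite{AK,LF02}. Slemrod \cite{Sl83} and Truskinovsky \cite{Tr} proposed to admit only those jumps which are limits of traveling waves of \eqref{NSK}. A wave $v=V((x-st)/\nu)$ with end states $v_\pm$ solves
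\begin{equation}\label{profile}
d(V)\big(d(V)V'\big)'+2s\,d(V)V'+p(V)-p(v_-)+s^2(V-v_-)=0.
\end{equation}
For $s=0$, there is an increasing profile $V_*$ from $v_\ell$ to $v_g$. For each small $s$, a nearby profile exists for exactly one pair $(v_-(s),v_+(s))$ near $(v_\ell,v_g)$; see Lemma \ref{lem:profile}. Thus the viscosity-capillarity criterion requires a phase boundary $x=\xi(t)$ to satisfy
\begin{equation}\label{kinetic}
v(t,\xi(t)\pm)=v_\pm(\dot\xi(t)).
\end{equation}
To first order, it says that the speed is proportional to the excess pressure:
\begin{equation}\label{first}
p(v_\pm(s))=p_*+\frac{\Gamma}{\Delta}\,s+O(s^2),\qquad \Gamma:=2\int_{v_\ell}^{v_g}\sqrt{2Q}\,dv,\quad \Delta:=v_g-v_\ell .
\end{equation}

\vspace{2mm}
Our goal is to prove that solutions of the Cauchy problem for \eqref{NSK} do select \eqref{kinetic} as $\nu\to0$, for general data of small total variation near equilibrium.

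On the side of the Euler system, BV solutions with a prescribed kinetic relation were constructed by LeFloch \cite{LF93} and by Colombo and Corli \cite{CC}. On the side of the regularization, Slemrod \cite{Sl89} and Joseph and LeFloch \cite{JL} treated the Riemann problem by self-similar approximations, in which the coefficients grow with time. The stability of a single diffuse phase boundary was studied by Zumbrun \cite{Zu} and Benzoni-Gavage \cite{BG}, and formal sharp interface expansions are given in \cite{DGKR}. See also \cite{CPSW} for stationary phase transitions.

For a monotone pressure, limits of \eqref{NSK} were obtained by compensated compactness in \cite{CH,GL}. Eun, Kang and Kim \cite{EKK} proved a contraction property for weak viscous-dispersive shocks, deduced that a Riemann shock is stable among zero viscosity-capillarity limits, and asked about the limit to stable BV solutions. For the Navier--Stokes system, the corresponding question was answered by Chen, Kang and Vasseur \cite{CKV}. Uniform BV bounds for strictly hyperbolic systems near a constant state are due to Bianchini and Bressan \cite{BB} for the identity viscosity matrix, and to Haspot and Jana \cite{HJ} for commuting viscosity matrices.

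These results do not cover phase transitions. The energy is not convex, the solution crosses the elliptic region, and the phase boundary has large amplitude. Moreover, by \eqref{first}, one side of a moving phase boundary is metastable. A droplet of width $O(\nu)$ is invisible to any estimate with an $o(1)$ error in $L^2$, but it may grow and change the limit. Hence one needs pointwise control at the scale $\nu$, through all interactions of waves. We know of no published convergence theorem for \eqref{NSK} with a moving phase boundary and general BV data.

\subsection{Main results}
We first state the uniform estimates, and then the zero viscosity-capillarity limit. As in \cite{CH,EKK,Sl85}, we use the effective velocity, and write
\[
U^\nu:=(v^\nu,h^\nu),\qquad h^\nu:=u^\nu-\nu\,d(v^\nu)v^\nu_x .
\]
The equilibrium is $U_*(x/\nu)$, where $U_*:=(V_*,-d(V_*)V_*')$. Given an integer $n_0$, let $\Dcal^\nu(\delta)$ be the set of functions
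\[
U_0(x)=(U_*+W_0)\Big(\frac{x-x_0}{\nu}\Big),\qquad x_0\in\RR,\qquad \|W_0\|_{L^\infty}+\|W_0'\|_{W^{n_0,1}}\le\delta .
\]

\begin{theorem}\label{thm:main}
Assume \eqref{Maxwell} and \eqref{kappa}. There exist an integer $n_0$ and constants $\delta_0,C>0$, depending only on $p$ and $\mu$, such that the following holds.\\
For any $\nu>0$, $\delta\le\delta_0$ and $U^\nu_0\in\Dcal^\nu(\delta)$, the system \eqref{NSK} has a global classical solution. There is a shift $\xi^\nu\in C^1([0,\infty))$ with $\xi^\nu(0)=x_0$ such that, for all $t,t'\ge0$,
\begin{gather}
\Big\|U^\nu(t)-U_*\Big(\frac{\cdot-\xi^\nu(t)}{\nu}\Big)\Big\|_{L^\infty}+\TV\Big(U^\nu(t)-U_*\Big(\frac{\cdot-\xi^\nu(t)}{\nu}\Big)\Big)\le C\delta,\label{BV}\\
\|\dot\xi^\nu\|_{L^\infty(0,\infty)}+\TV\big(\dot\xi^\nu;(0,\infty)\big)\le C\delta,\label{shiftBV}\\
\|U^\nu(t)-U^\nu(t')\|_{L^1}\le C\delta|t-t'|,\qquad \|u^\nu(t)-h^\nu(t)\|_{L^1}\le C\nu.\label{Lip}
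\end{gather}
Moreover, any two solutions with data in $\Dcal^\nu(\delta_0)$ satisfy
\begin{equation}\label{L1}
\|U^\nu(t)-\hat U^\nu(t)\|_{L^1}\le C\|U_0^\nu-\hat U_0^\nu\|_{L^1},\qquad t\ge0.
\end{equation}
\end{theorem}

To state the limit, let $\bar U_*$ be equal to $(v_\ell,0)$ for $x<0$ and to $(v_g,0)$ for $x>0$. Let $\Dcal(\delta)$ be the set of functions $\bar U_*(\cdot-x_0)+W^0$ with $x_0\in\RR$ and $\|W^0\|_{L^\infty}+\TV(W^0)\le\delta$. Every such function is the $L^1_{loc}$ limit of data in $\Dcal^\nu(C\delta)$: take $U_*((\cdot-x_0)/\nu)$ and add the mollification of $W^0$ at the scale $\nu$.

\begin{theorem}\label{thm:limit}
Assume \eqref{Maxwell} and \eqref{kappa}. There exists $\delta_1>0$ such that the following holds. Let $\delta\le\delta_1$, and let $U_0^\nu\in\Dcal^\nu(\delta)$ converge in $L^1_{loc}$ to $U^0\in\Dcal(\delta)$ as $\nu\to0$.
\begin{enumerate}
\item Every sequence $\nu\to0$ has a subsequence along which $(v^\nu,u^\nu)\to U=(v,u)$ in $C([0,T];L^1_{loc})$ for all $T$, and $\xi^\nu\to\xi$ locally uniformly. The limit is a weak solution of \eqref{Euler} with datum $U^0$, and
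\begin{equation}\label{entropy}
\big(\tfrac12u^2+Q(v)\big)_t+\big(u(p(v)-p_*)\big)_x\le0 .
\end{equation}
For all $t$, we have $U(t)\in\Dcal(C\delta)$, with its only phase boundary at $x=\xi(t)$. The speed $\dot\xi$ has bounded variation, and the kinetic relation \eqref{kinetic} holds for a.e. $t>0$.
\item If in addition $p''(v_\ell)\ne0$ and $p''(v_g)\ne0$, then the whole family converges. The limit $U(t)=S_tU^0$ depends only on $U^0$, and
\[
\|S_tU^0-S_t\hat U^0\|_{L^1}\le C\|U^0-\hat U^0\|_{L^1},\qquad t\ge0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
(1) The limit may contain infinitely many shocks and rarefactions, which form, interact, and are reflected and transmitted by the phase boundary. The jump $v_g-v_\ell$ is not assumed to be small. The $L^\infty$ bound in \eqref{BV} excludes nucleation for all time.\\
(2) The constant $\frac14$ in \eqref{kappa} is a restriction of our method: it makes the diffusion in the variables $(v,h)$ scalar. We do not treat other values of $c$ in $\kappa=c\mu^2v^3$, and in particular not the range $c\le\frac9{100}$ of \cite{EKK}. We also do not treat large perturbations or fast phase boundaries.
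\end{remark}

The proof couples two linear estimates. In each phase, we prove an $L^1$ estimate with source terms, which also records the direction in which the waves travel. It follows the strategy of Bianchini and Bressan \cite{BB}: the coupling of the two families must be removed exactly on traveling waves, and the remainder is bounded by interaction functionals. Our version controls all the remainders by one two-point Wronskian, and uses an explicit kernel in place of a center manifold. Near the phase boundary, we prove exponential decay in a space with different weights for incoming and outgoing waves, in the spirit of Sattinger \cite{Sa}. The two estimates can be combined because outgoing waves return to the phase boundary only with a small amplitude.

\vspace{2mm}
In Section \ref{sec:trans}, we write \eqref{NSK} as a parabolic system in a moving frame and restate Theorem \ref{thm:main}. Section \ref{sec:proof} reduces this statement to Propositions \ref{prop:bulk} and \ref{prop:lin}, which are proved in Sections \ref{sec:bulk} and \ref{sec:lin}. Theorem \ref{thm:limit} is proved in Section \ref{sec:limit}.

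\section{Transformation of the system}\label{sec:trans}
By the scaling $U^\nu(t,x)=U(t/\nu,(x-x_0)/\nu)$, we may take $\nu=1$ and $x_0=0$. Since $\kappa/v^5=d^2$, the system \eqref{NSK} reads
\begin{equation}\label{vu}
v_t=u_x,\qquad u_t=\big(M[v]+2d(v)u_x\big)_x,\qquad M[v]:=Q'(v)-d(v)\big(d(v)v_x\big)_x .
\end{equation}
Using $(d\,v_x)_t=(d\,u_x)_x$, we find that $U=(v,h)$ solves
\begin{equation}\label{par}
U_t=\Ncal(U):=(d(v)U_x)_x-f(U)_x,\qquad f(U):=(-h,p(v)).
\end{equation}
The linearization of $\Ncal$ at $U$, acting on $Z=(\phi,\psi)$, is
\[
\Lcal_UZ:=\big(d(v)Z_x+d'(v)\phi\,U_x\big)_x-\big(f'(U)Z\big)_x,\qquad \Lcal_*:=\Lcal_{U_*}.
\]

$\bullet$ \textbf{Notation:} Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $p$ and $\mu$. We write $\langle\cdot,\cdot\rangle$ for the $L^2(\RR)$ pairing. Let $c(v):=\sqrt{-p'(v)}$, and let $c_-,d_-$ and $c_+,d_+$ be the values of $c,d$ at $v_\ell$ and $v_g$. We fix three exponential rates
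\[
k_0:=\min_\pm\frac{c_\pm}{2d_\pm},\qquad k_1:=\frac{k_0}2,\qquad k:=\min_\pm\frac{\min(1,c_\pm)}{100\,d_\pm},
\]
and a smooth function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$.

\vspace{2mm}
The profile $V_*$ solves $d(V_*)V_*'=\sqrt{2Q(V_*)}$, and tends to its limits at the rates $c_\pm/d_\pm$. Let $L_*$ be the linearization of $M$ at $V_*$. It is a symmetric Sturm--Liouville operator with $L_*V_*'=0$. Since $V_*'>0$, we have $L_*\ge0$. A solution of $L_*\phi=0$ which grows more slowly than $e^{k_0|y|}$ is a multiple of $V_*'$, because its Wronskian with $V_*'$ vanishes. Note also that $\langle1,V_*'\rangle=\Delta$ and $\langle 2d(V_*)V_*',V_*'\rangle=\Gamma$.

The following lemma is classical. We include the proof to fix the normalization.

\begin{lemma}\label{lem:profile}
For small $|s|$, there is a locally unique solution $V^s$ of \eqref{profile} near $V_*$ such that $\langle V^s-V_*,V_*'\rangle=-s$. Its end states $v_\pm(s)$ are smooth in $s$ and satisfy \eqref{first}. The functions
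\[
U^s:=\big(V^s,-sV^s-d(V^s)(V^s)'\big),\qquad U^s_\pm:=(v_\pm(s),-sv_\pm(s))
\]
satisfy $\Ncal(U^s)+sU^s_y=0$ and $|\rd_y^n\rd_s^m(U^s-U^s_\pm)|\le C_{n,m}e^{-k_0|y|}$ for $\pm y\ge0$.
\end{lemma}
\begin{proof}
Equation \eqref{profile} is $M[V]-2s\,d(V)V'-s^2V=J$ for a constant $J$. For small $(s,J)$, let $v_-$ and $v_+$ be the roots of $Q'(v)-s^2v=J$ near $v_\ell$ and $v_g$. With $\Theta:=(V_*-v_\ell)/\Delta$, we look for
\[
V=V_*+(v_+-v_g)\Theta+(v_--v_\ell)(1-\Theta)+w,\qquad \cosh(k_0y)\,w\in H^2 .
\]
At $s=0$, the derivative of the equation and of the normalization with respect to $(w,J)$ is $(L_*\phi-J,\langle\phi,V_*'\rangle)$, where $\phi$ is the variation of $V$. On the weighted space, $L_*$ has kernel $\RR V_*'$ and range $\{V_*'\}^\perp$. Since $\langle L_*\phi-J,V_*'\rangle=-J\Delta$, this derivative is invertible, and the implicit function theorem applies. Differentiating in $s$ and pairing with $V_*'$ gives $J'(0)=-\Gamma/\Delta$, hence \eqref{first}.
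\end{proof}

We define the shift by the ODE
\begin{equation}\label{shift}
\dot\xi(t)=s(t):=-\big\langle v(t,\xi(t)+\cdot)-V_*,\,V_*'\big\rangle,\qquad \xi(0)=0 .
\end{equation}
In the moving frame $y=x-\xi(t)$, the function $\Ucal(t,y):=U(t,y+\xi(t))$ solves the autonomous equation $\Ucal_t=\Ncal(\Ucal)+s\,\Ucal_y$. Its linearization, for $Y=(\phi,\psi)$, is
\begin{equation}\label{linY}
Y_t=\Lcal_{\Ucal}Y+sY_y-\langle\phi,V_*'\rangle\,\Ucal_y .
\end{equation}
In particular, $Y=\Ucal_t$ solves \eqref{linY}. We also decompose
\begin{equation}\label{decomp}
\Ucal(t,y)=U^{s(t)}(y)+(0,g(t))+W(t,y),
\end{equation}
where $g(t)$ is chosen so that the second component of $W$ is orthogonal to $V_*'$. By \eqref{shift} and Lemma \ref{lem:profile}, so is the first component. In these variables, Theorem \ref{thm:main} takes the following form.

\begin{theorem}\label{thm:main2}
There exist $n_0$ and $\delta_*>0$ such that, if $\delta\le\delta_*$ and $U_0=U_*+W_0$ with $\|W_0\|_{L^\infty}+\|W_0'\|_{W^{n_0,1}}\le\delta$, then \eqref{par} has a global classical solution, and
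\begin{gather}
\sup_{t\ge0}\Big(\|\Ucal-U_*\|_{C^2}+\|(\Ucal-U_*)_y\|_{W^{2,1}}+\|\Ucal_t\|_{L^1}\Big)+\int_0^\infty(|\dot s|+|\dot g|)\,dt\le C\delta,\label{est1}\\
\int_0^\infty|W(t,y)|\,dt\le C\delta(1+|y|)\qquad\text{for all }y\in\RR.\label{est2}
\end{gather}
Moreover, $U(t)\in\Dcal^1(C\delta)$ for $t\ge1$, and any two such solutions satisfy \eqref{L1}.
\end{theorem}

Estimates \eqref{BV}--\eqref{Lip} follow from \eqref{est1} by scaling. For \eqref{L1}, it remains to consider data in $\Dcal^1(\delta_0)$ centered at two different points, at a distance $a$. We fix $a_0\ll\delta_*$ and $\delta_0\ll a_0$. If $a\le a_0$, both data satisfy the hypothesis of Theorem \ref{thm:main2} with the same center. If $a\ge a_0$, we integrate $v_0-\hat v_0$ over the $1$-neighborhood of the segment between the centers, and obtain $a\lesssim\|U_0-\hat U_0\|_{L^1}$. We then translate one solution by $a$, which costs $Ca$ in $L^1$ by \eqref{BV}. Thus Theorem \ref{thm:main2} implies Theorem \ref{thm:main}.

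\section{Proof of Theorem \ref{thm:main2}}\label{sec:proof}

\subsection{Preliminaries on parabolic estimates}
Fix $T>0$. For integers $0\le\tau\le T$ and $l\in\mathbb Z$, let $I_\tau:=[\tau,\tau+1]\cap[0,T]$, and let $[Z]_{n}(\tau,l)$ be the supremum of $|\rd_x^mZ|$ over $m\le n$ and $(t,x)\in I_\tau\times[l,l+1]$. We set
\[
\|Z\|_{1,n}:=\sum_{\tau,l}[Z]_n(\tau,l),\qquad \|Z\|_{\infty,n}:=\sup_\tau\sum_l[Z]_n(\tau,l).
\]
We use the following standard interior estimate; see \cite{Ei,LSU}.

\begin{lemma}\label{lem:par}
Let $Z$ solve $Z_t=\sum_i(d_i\rd_i^2Z+A_i\rd_iZ)+A_0Z+F$ in one or two space dimensions. Assume that the $d_i$ are scalar and uniformly positive, and that the coefficients have sufficiently many bounded spatial derivatives. Then the spatial derivatives of $Z$ up to order $n$ on a unit block are bounded by a constant times the sum of:
\begin{itemize}
\item the $L^1$ norm of $Z$ on the block enlarged by one unit in space and toward the past, within $t\ge0$;
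\item the supremum there of the spatial derivatives of $F$ up to order $n+2$;
\item for $\tau=0$ only, the corresponding supremum for $Z(0)$.
\end{itemize}
\end{lemma}

All higher norms below are bounded, by this lemma or by weighted energy estimates, in terms of low norms and initial data. So only a fixed number of derivatives of the data is used, and we take $n_0$ larger than this number.

Near the phase boundary, we use the norms
\[
|Y|_n:=\Big\|\frac{Y}{\cosh (ky)}\Big\|_{H^n},\qquad \Ical(Y):=\int_0^T|Y(t)|_0\,dt,\qquad N(Y):=\|Y(0)\|_{W^{10,1}}+\Ical(Y).
\]

\subsection{Construction of the outer solutions}
A local classical solution of \eqref{par} exists, and can be continued as long as it stays close to a translate of $U_*$ in $C^2$; see \cite{Ei,LSU}. For a small constant $\e\ge\delta$, we make the a priori assumption
\begin{equation}\label{apriori}
\sup_{t\le T}\Big(\|\Ucal-U_*\|_{C^2}+\|(\Ucal-U_*)_y\|_{L^1}\Big)+\Ical(\Ucal_t)\le\e .
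\end{equation}
The Schauder estimates then control the higher derivatives. Also, $(\Ucal-U_*)_y$ solves a linear system as in Lemma \ref{lem:par}, with the source $(\Lcal_\Ucal-\Lcal_*)U_*'+sU_*''=O(\e e^{-k_0|y|})$. Therefore,
\begin{equation}\label{reg}
\sup_{t\le T}\Big(\|\Ucal-U_*\|_{C^{n_0-2}}+|s|+|g|\Big)+\|(\Ucal-U_*)_y\|_{\infty,12}\lesssim\e .
\end{equation}
For a solution of \eqref{linY}, weighted energy estimates give $|Y(t)|_9\lesssim|Y(t')|_0$ for $\frac12\le t-t'\le2$, and $|Y(t)|_9\lesssim|Y(0)|_9$ for $t\le1$. Hence
\begin{equation}\label{smoothY}
\sum_\tau\sup_{t\in I_\tau}|Y(t)|_9\lesssim N(Y).
\end{equation}
In particular, $N(\Ucal_t)\lesssim\e$.

We now remove the profile from the solution and extend each phase to the whole line. With $y=x-\xi(t)$, define
\[
B^\pm(t):=U_\pm^{s(t)}+(0,g(t)),\qquad U^\pm(t,x):=B^\pm(t)+\chi(\pm y)W(t,y),
\]
and let $R^\pm:=U^\pm_t-\Ncal(U^\pm)$, where the time derivative is taken at fixed $x$.

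\begin{lemma}\label{lem:outer}
Under \eqref{apriori} with $\e$ small,
\begin{equation}\label{ell}
|W|_{11}+|\dot s|+|\dot g|\lesssim|\Ucal_t|_9 .
\end{equation}
Moreover, $R^\pm=\dot B^\pm(t)$ for $\pm y\le0$, and $|\rd_x^mR^\pm|\lesssim e^{-(k_0-k)|y|}|\Ucal_t|_9$ for $\pm y\ge0$ and $m\le8$.
\end{lemma}
\begin{proof}
The bounds for $\dot s$ and $\dot g$ follow by differentiating their definitions. Put $\bar U:=U^s+(0,g)$. Since $\Ncal(\bar U)+s\bar U_y=0$,
\begin{equation}\label{Weq}
\Ucal_t=\Ncal(\bar U+W)-\Ncal(\bar U)+sW_y .
\end{equation}
The right-hand side is $\Lcal_*W$, up to a second order operator with coefficients $O(\e)$. The spatial exponents of the limiting operators at $\pm\infty$ are $0$ and $\pm c/d$. Hence $\Lcal_*$ is Fredholm for the norms $|\cdot|_n$.

Suppose that $\Lcal_*(\phi,\psi)=0$, and let $\omega:=\psi+(d(V_*)\phi)_y$ be the perturbation of $u$. By \eqref{vu}, $\omega$ and $L_*\phi$ are constant. Pairing with $V_*'$ shows that $L_*\phi=0$. So the kernel is spanned by $U_*'$ and $(0,1)$, and the two orthogonality conditions on $W$ remove it. Thus $|W|_{11}\lesssim|\Lcal_*W|_9$, which gives \eqref{ell}.

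For $y\le1$, the claims on $R^+$ follow from the definition and \eqref{ell}. For $y\ge1$, we use \eqref{Weq} and $\Ncal(B^+)=0$ to write
\[
R^+=-\dot s\,\rd_s(U^s-U^s_+)+\big[\Ncal(\bar U+W)-\Ncal(\bar U)\big]-\big[\Ncal(B^++W)-\Ncal(B^+)\big].
\]
The difference of the brackets vanishes if $W=0$ or if $\bar U=B^+$. It is therefore $O(e^{-k_0y})$ times derivatives of $W$ of order at most two. The same argument applies to $R^-$.
\end{proof}

\subsection{Main propositions}
The first proposition concerns a single phase. For $v$ near $v_\ell$ or $v_g$, the eigenvalues and left eigenvectors of $f'$ are
\[
\lambda_1=-c(v),\qquad \lambda_2=c(v),\qquad \ell_j=(-\lambda_j,1).
\]
If $U_t=\Ncal(U)+R$, then
\begin{equation}\label{Zalpha}
Z^1:=U_x,\quad Z^2:=\Ncal(U)\qquad\text{solve}\qquad Z^\alpha_t=\Lcal_UZ^\alpha+F^\alpha,
\end{equation}
with $F^1:=R_x$ and $F^2:=\Lcal_UR$.

\begin{prop}\label{prop:bulk}
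Let $U^\circ$ be $(v_\ell,0)$ or $(v_g,0)$. For $\e$ small enough, the following holds. Let $U_t=\Ncal(U)+R$ on $[0,T]\times\RR$, with
\begin{equation}\label{H}
\|U-U^\circ\|_{L^\infty}+\|U_x\|_{\infty,12}+\|R\|_{L^\infty}+\|R\|_{L^1_tL^\infty_x}+\|F^1\|_{1,6}+\|F^2\|_{1,6}\le\e .
\end{equation}
Let $Z$ be a bounded solution of $Z_t=\Lcal_UZ+F$, and put $\Fcal:=\|Z(0)\|_{W^{7,1}}+\|F\|_{1,6}$. Then, for any $C^1$ curve $\gamma$ with $|\dot\gamma|\le\e$,
\begin{gather}
\|Z\|_{\infty,4}+\int_0^T\|Z(t)\|_{C^2([\gamma(t),\gamma(t)+1])}\,dt\le C\Fcal,\label{bulk1}\\
\int_0^T\!\!\int_{\gamma(t)}^{\gamma(t)+1}|\ell_1\cdot Z|\le C\|Z(0)\|_{L^1}+C\int_0^T\!\!\int_\RR\min\big(1,e^{k_1(x-\gamma(t))}\big)|F|+C\e\Fcal.\label{bulk2}
\end{gather}
The mirror image of \eqref{bulk2} holds for $\ell_2\cdot Z$.
\end{prop}

Estimate \eqref{bulk2} says that a source on the left of the curve produces almost no $1$-waves on it. By \eqref{reg}, \eqref{smoothY} and Lemma \ref{lem:outer}, the outer solutions satisfy \eqref{H} with $C\e$ in place of $\e$. Indeed, their sources $F^\alpha$ vanish for $\pm y\le0$, where $U^\pm$ and $R^\pm$ do not depend on $x$, and so
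\begin{equation}\label{Falpha}
\|F^1\|_{1,6}+\|F^2\|_{1,6}\lesssim N(\Ucal_t).
\end{equation}

The second proposition is the linearized estimate on the whole line.

\begin{prop}\label{prop:lin}
Under \eqref{apriori} with $\e$ small enough, every bounded solution of \eqref{linY} satisfies
\[
N(Y)+\sup_{t\le T}\|Y(t)\|_{L^1}\le C\|Y(0)\|_{W^{10,1}} .
\]
\end{prop}

We now show that these propositions imply Theorem \ref{thm:main2}.

\step1 We have $\|\Ucal_t(0)\|_{W^{10,1}}\lesssim\delta$. Hence Proposition \ref{prop:lin} gives $N(\Ucal_t)+\sup_t\|\Ucal_t\|_{L^1}\lesssim\delta$. By \eqref{smoothY} and \eqref{ell},
\begin{equation}\label{close1}
\sup_{t\le T}\big(|W|_{11}+|s|+|g|\big)+\int_0^T\big(|W|_{11}+|\dot s|+|\dot g|\big)dt\lesssim\delta .
\end{equation}
Next, we apply \eqref{bulk1} to $Z=U^\pm_x$, with $\gamma=\xi+r$. By \eqref{Falpha},
\begin{equation}\label{close2}
\|U^\pm_x\|_{\infty,4}+\sup_{r\in\RR}\int_0^T|U_x^\pm(t,\xi(t)+r)|\,dt\lesssim\delta .
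\end{equation}
Since $W_y=U^\pm_x$ for $\pm y\ge1$, estimates \eqref{close1} and \eqref{close2} yield \eqref{est1} and \eqref{est2} on $[0,T]$. In particular, the left-hand side of \eqref{apriori} is at most $C\delta$. For $\delta_*\ll\e$, a continuation argument shows that the solution is global and that these estimates hold for all $T$. Lemma \ref{lem:par}, applied to $(\Ucal-U_*)_y$, gives $U(t)\in\Dcal^1(C\delta)$ for $t\ge1$.

\step2 The admissible data form a convex set. Let $U^\vartheta$ be the solution with datum $\hat U_0+\vartheta(U_0-\hat U_0)$, $\vartheta\in[0,1]$. Then $Y:=\rd_\vartheta\Ucal^\vartheta$ solves \eqref{linY} with $Y(0)=U_0-\hat U_0$, and
\[
\rd_\vartheta U^\vartheta(t,y+\xi)=Y-(\rd_\vartheta\xi)\,\Ucal_y,\qquad \rd_\vartheta\xi=-\int_0^t\langle\phi,V_*'\rangle\,dt' .
\]
Parabolic smoothing on $[0,1]$ gives $\sup_{t\le1}\|Y(t)\|_{L^1}+\|Y(1)\|_{W^{10,1}}\lesssim\|Y(0)\|_{L^1}$. Applying Proposition \ref{prop:lin} from the time $t=1$, we get $\|Y(t)\|_{L^1}+|\rd_\vartheta\xi(t)|\lesssim\|Y(0)\|_{L^1}$ for all $t$. Integration in $\vartheta$ proves \eqref{L1}. \qed

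\section{Proof of Proposition \ref{prop:bulk}}\label{sec:bulk}
In this section, $\{i,j\}=\{1,2\}$, and $c^\circ,d^\circ,\lambda_j^\circ$ are the values at $U^\circ$. For $Z=(\phi,\psi)$ and the solutions $Z^\alpha$ in \eqref{Zalpha}, we write
\[
z_j:=\ell_j(v)\cdot Z,\qquad z_j^\alpha:=\ell_j(v)\cdot Z^\alpha,\qquad \zz:=(z_j^\alpha)_{j,\alpha}\in\RR^4 .
\]
Since $Z^2=d\,Z^1_x+O(|Z^1|)$, we have $|Z^1|+|Z^1_x|+|Z^2|\lesssim|\zz|\lesssim\e$.

\subsection{The two-point Wronskian}
Define the matrices
\[
\Omega^\alpha(t,x,y):=Z(t,x)\otimes Z^\alpha(t,y)-Z^\alpha(t,x)\otimes Z(t,y),\qquad\alpha=1,2.
\]
They vanish if $U$ is a traveling wave and $Z$ is a multiple of $U_x$. We set
\[
\mathcal M:=\sup_{t\le T}\|Z(t)\|_{L^1},\qquad \Jcal:=\sum_\alpha\int_0^T\!\!\iint e^{-k|x-y|}|\Omega^\alpha|\,dx\,dy\,dt .
\]
Both are finite for finite $T$ by linear parabolic theory. All the errors will be bounded by the densities
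\begin{align*}
q(t,x)&:=\sum_\alpha\sum_{m+n\le2}\sup_y e^{-k|x-y|}\big|\rd_x^m\rd_y^n\Omega^\alpha(t,x,y)\big|,\\
\rho(t,x)&:=|U_x||F|+|Z|\big(\|R(t)\|_{L^\infty}+\|F^1(t)\|_{L^\infty}+\|F^2(t)\|_{L^\infty}\big).
\end{align*}

Lemma \ref{lem:par} gives $\|Z\|_{\infty,4}\lesssim\mathcal M+\Fcal$. The function $\Omega^\alpha$ solves the system obtained by letting $\Lcal_U$ act on each of its two variables. Its principal part is the scalar operator $d(v(x))\rd_x^2+d(v(y))\rd_y^2$, and its sources are tensor products of $F$ with $Z^\alpha$ and of $Z$ with $F^\alpha$. We apply Lemma \ref{lem:par} in two dimensions and sum over the blocks with the weight $e^{-k|x-y|}$. Using \eqref{H}, we obtain
\begin{equation}\label{qint}
\int_0^T\!\!\int_\RR(q+\rho)\,dx\,dt\lesssim\Jcal+\e(\mathcal M+\Fcal).
\end{equation}

\subsection{Localization near traveling waves}
Let $\eta:=\min(1,c^\circ)/8$. Where $z_i^1\ne0$, define
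\[
\sigma_i:=-\frac{z_i^2}{z_i^1},\qquad \varrho_i:=\Big(\frac{z_j^1}{z_i^1},\ \frac{z_j^2}{z_i^1},\ \lambda_i^\circ-\sigma_i\Big)\in\RR^3 .
\]
For a weak traveling wave of the $i$-th family, $\sigma_i$ is the speed and $\varrho_i$ is small. Let $\theta_i$ be a smooth function of $\varrho_i$, with values in $[0,1]$, equal to $1$ for $|\varrho_i|\le\eta$ and supported in $|\varrho_i|<2\eta$. We put $\theta_i=0$ where $z_i^1=0$. We divide the $(t,x)$-plane by
\[
\Gcal_i:=\{z_i^1\ne0,\ |\varrho_i|<\eta\},\qquad \Gcal_i':=\{z_i^1\ne0,\ |\varrho_i|<2\eta\},\qquad \Bcal:=(\Gcal_1\cup\Gcal_2)^c .
\]
The sets $\Gcal_1'$ and $\Gcal_2'$ are disjoint. On $\Gcal_i'$, we have $|\zz|\lesssim|z_i^1|$ and $|\sigma_i-\lambda_i^\circ|\le c^\circ/4$.

The next lemma shows that an approximate traveling wave must belong to one of the two families.

\begin{lemma}\label{lem:ode}
Fix $(t,x)\in\Bcal$. Suppose that $P:=AZ^2+BZ^1$, with constants satisfying $A^2+B^2=1$, obeys $|P(y)|+|P_y(y)|\le Ee^{k|y-x|}$ for all $y$. Then $|\zz(x)|\lesssim E$.
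\end{lemma}
\begin{proof}
The case $A=0$ is immediate. Otherwise, put $\sigma:=B/A$. The definition of $Z^2$ gives, for $l=1,2$,
\begin{equation}\label{ode}
(d\,z_l^1)_y=(\lambda_l^\circ-\sigma)z_l^1+O(\e|Z^1|)+A^{-1}\ell_l\cdot P .
\end{equation}
Let $\|\cdot\|_m$ be the supremum norm in $y$ with the weight $e^{-m|y-x|}$. If $|\lambda_l^\circ-\sigma|\ge\eta/2$, then $|A||\lambda_l^\circ-\sigma|\gtrsim1$. As $z^1_l$ is bounded, we can integrate \eqref{ode} from the side of infinity where the kernel decays. This gives
\begin{equation}\label{res}
\|z_l^1\|_m\lesssim\e\|Z^1\|_m+E\qquad\text{for }\ k\le m\le\frac{|\lambda_l^\circ-\sigma|}{4d^\circ}.
\end{equation}

Suppose first that $|\lambda_l^\circ-\sigma|\ge\eta/2$ for both $l$. Then $\|Z^1\|_k\lesssim E$. If $|\sigma|$ is below a fixed large constant, $Z^2=A^{-1}P-\sigma Z^1$ is also $O(E)$ at $x$. If $|\sigma|$ is above it, the same integration applied to
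\[
(d\,Z^1_y)_y+\sigma Z^1_y=A^{-1}P_y+O(|Z^1|+|Z^1_y|)
\]
gives $\|Z^1_y\|_k\lesssim E$. In both cases $|\zz(x)|\lesssim E$.

Suppose now that $|\lambda_i^\circ-\sigma|<\eta/2$, so that $|A|\gtrsim1$. Take $m=2\eta/d^\circ$. Then \eqref{res} holds for $l=j$. Integrating \eqref{ode} for $l=i$ from the point $x$, we get $\|z_i^1\|_m\lesssim|z_i^1(x)|+\e\|Z^1\|_m+E$. Hence, at the point $x$,
\[
|z_j^1|\lesssim\e|z_i^1|+E,\qquad z_l^2=-\sigma z_l^1+O(E)\quad(l=1,2).
\]
If $|z_i^1(x)|>CE$ with $C$ large, these relations give $|\varrho_i|<\eta$, which contradicts $(t,x)\in\Bcal$. Therefore $|\zz(x)|\lesssim E$.
\end{proof}

It follows that quadratic terms are harmless on $\Bcal$.

\begin{lemma}\label{lem:bad}
On $\Bcal$, we have $|Z||\zz|+|Z^1||Z_x|\lesssim q$. On $\Bcal\cap\Gcal_i'$, we also have $|Z||\zz_x|\lesssim q$.
\end{lemma}
\begin{proof}
Suppose $Z(x)\ne0$, and let $b_\alpha:=Z^\alpha(x)\cdot Z(x)/|Z(x)|$. By the definition of $q$,
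\[
\big||Z(x)|\,\rd_y^nZ^\alpha(y)-b_\alpha\,\rd_y^nZ(y)\big|\le q(x)e^{k|x-y|},\qquad n\le2 .
\]
So Lemma \ref{lem:ode} applies with $E\lesssim q(x)/|Z(x)|$, where $(A,B)$ is a unit vector parallel to $(b_1,-b_2)$. If $b_1=b_2=0$, any unit vector works. This proves $|Z||\zz|\lesssim q$.

Next, $|Z\otimes Z^\alpha_x-Z^\alpha\otimes Z_x|\le q$ at every point. For $\alpha=1$, this gives $|Z^1||Z_x|\le q+|Z||Z^1_x|\lesssim q$. On $\Gcal_i'$, we have $|Z^2|\lesssim|Z^1|$, and hence $|Z||Z_x^2|\le q+|Z^2||Z_x|\lesssim q$.
\end{proof}

On $\Gcal_i'$, derivatives along the wave are harmless.

\begin{lemma}\label{lem:good}
Fix $(t,y)\in\Gcal_i'$. Let $\sigma$ be the number $\sigma_i(t,y)$, and let $D:=\rd_t+\sigma\rd_x$. Then
\begin{equation}\label{good1}
|z_i(y)|\,\big|D(v,\zz)(x)\big|\lesssim(q+\rho)(y)\,e^{k|x-y|}\qquad\text{for all }x,
\end{equation}
and, at the point $(t,y)$,
\begin{equation}\label{good2}
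|\zz|\big(|Dz_i|+|z_i||\rd_x\sigma_i|+|z_i||D\sigma_i|\big)\lesssim q+\rho .
\end{equation}
\end{lemma}
\begin{proof}
Let $P:=Z^2+\sigma Z^1$. Since $z_i^2(y)+\sigma z_i^1(y)=0$,
\[
z_i(y)P(x)=\big[z_i(y)Z^2(x)-z_i^2(y)Z(x)\big]+\sigma\big[z_i(y)Z^1(x)-z_i^1(y)Z(x)\big].
\]
The brackets are components of $\Omega^2(y,x)$ and $\Omega^1(y,x)$. Hence
\[
|z_i(y)||\rd_x^nP(x)|\lesssim q(y)e^{k|x-y|},\qquad n\le2 .
\]
By \eqref{Zalpha} and the identity $Z^2_x=\Lcal_UZ^1$,
\[
DU=P+R,\qquad DZ^1=P_x+F^1,\qquad DZ^2=\Lcal_UP+F^2 .
\]
This proves \eqref{good1}.

The last two terms of \eqref{good2} are then bounded, because $|\zz||D\sigma_i|\lesssim|D\zz|$ and $z_i^1\rd_x\sigma_i=-\rd_x(\ell_i\cdot P)$ at $y$. For the first term, we write
\[
z_i^1Dz_i=(z_i^1Dz_i-z_iDz_i^1)+z_iDz_i^1 .
\]
The last product is covered by \eqref{good1}. The functions $Z$ and $Z^1$ solve the same linear system, with sources $F$ and $F^1$. So the expression in parentheses is a bounded combination of $z_i^1\rd_x^nZ-z_i\rd_x^nZ^1$, $n\le2$, and of $z_i^1F-z_iF^1$. It is therefore $O(q+\rho)$.
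\end{proof}

\subsection{Reduction to scalar equations}
We now decouple the two families, up to integrable errors.

\begin{lemma}\label{lem:red}
There are Lipschitz functions $\Lambda_j(t,x)$ and kernels $K_j(t,x,y)$, depending on $U$ but not on $Z$, such that
\[
|\Lambda_j-\lambda_j^\circ|\lesssim\e,\qquad |K_j(t,x,y)|\lesssim\e\,e^{-2k_0|x-y|},
\]
and such that $a_j(x):=z_j(x)-\int K_j(x,y)z_i(y)\,dy$ solves
\begin{equation}\label{scalar}
\rd_ta_j+(\Lambda_ja_j)_x-(d\,a_j)_{xx}=\ell_j\cdot F+e_j,\qquad \|e_j\|_{L^1_{t,x}}\lesssim\|q+\rho\|_{L^1_{t,x}} .
\end{equation}
\end{lemma}
\begin{proof}
\step1 We compute the equation for $z_j$. Let $H:=\phi\,U_x-v_xZ$, whose entries are entries of $\Omega^1(x,x)$. Then $\Lcal_UZ=(dZ)_{xx}-(f'Z)_x+(d'H)_x$. Write $R=(R_1,R_2)$. Using $v_t=h_x+(d\,v_x)_x+R_1$, a direct computation gives
\begin{multline*}
\rd_tz_j+(\lambda_jz_j)_x-(d\,z_j)_{xx}=(d\lambda_j'\,v_x\phi)_x+d\lambda_j'(v_x\phi_x-v_{xx}\phi)\\
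+\lambda_j'(v_x\psi-h_x\phi)+\ell_j\cdot(d'H)_x-\lambda_j'\phi R_1+\ell_j\cdot F .
\end{multline*}
All the terms on the right, except the first and the last, are $O(q+\rho)$. Since $\phi=(z_i-z_j)/(2\lambda_j)$, we obtain
\begin{equation}\label{zeq}
\rd_tz_j+\big((\lambda_j+b)z_j\big)_x-(d\,z_j)_{xx}=(b\,z_i)_x+\ell_j\cdot F+O(q+\rho),\qquad b:=\frac{d\,c'}{2c}\,v_x .
\end{equation}

\step2 We split the coupling term as
\[
b\,z_i=\theta_ib\,z_i+\theta_jb\,\frac{z_i^1}{z_j^1}\,z_j+\frac{\theta_jb}{z_j^1}\big(z_j^1z_i-z_i^1z_j\big)+(1-\theta_1-\theta_2)b\,z_i .
\]
Each term is linear in $Z$, with coefficients that are Lipschitz in $(v,\zz)$ and homogeneous of degree one in $\zz$. The $x$-derivatives of the last two terms vanish a.e. on $\{\zz=0\}$. We claim that they are $O(q)$ elsewhere.

For the fourth term, the derivative is supported in $\Bcal$. It is bounded by $|Z||\zz|+|Z^1||Z_x|$, plus $|Z||\zz_x|$ on $\Gcal_1'\cup\Gcal_2'$. So Lemma \ref{lem:bad} applies. For the third term, the expression in parentheses and its derivative are $O(q)$. The factor $b/z_j^1$ and its derivative are bounded on $\Gcal_j'$, since $|Z^1_x|\lesssim|z_j^1|$ there. When the derivative falls on $\theta_j$, we get a term of size $|Z||\zz_x|$ supported in $\Bcal\cap\Gcal_j'$, and Lemma \ref{lem:bad} applies again. This proves the claim.

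The second term is a convection. We set
\[
\Lambda_j:=\lambda_j+b-\theta_jb\,z_i^1/z_j^1,\qquad w:=\theta_ib\,z_i .
\]
Then $\Lambda_j$ is a Lipschitz function of $(v,\zz)$, and \eqref{zeq} becomes
\begin{equation}\label{zeq2}
\rd_tz_j+(\Lambda_jz_j)_x-(d\,z_j)_{xx}=w_x+\ell_j\cdot F+O(q+\rho).
\end{equation}

\step3 The source $w$ is supported in $\Gcal_i'$ and travels with the speed $\sigma_i$. We subtract the response that it would produce if it were an exact traveling wave. Take $j=2$, $i=1$. For $(t,y)\in\Gcal_1'$, let
\[
G(x,y):=\frac{\mathbf 1_{\{x<y\}}}{d(v(x))}\exp\Big(-\int_x^y\frac{\Lambda_2(y')-\sigma_1(y)}{d(v(y'))}\,dy'\Big).
\]
For $j=1$, $i=2$, we use the same formula with $\Lambda_1-\sigma_2$, and with $-\mathbf 1_{\{x>y\}}$ in place of $\mathbf 1_{\{x<y\}}$. In both cases,
\[
\big(\Lambda_j(x)-\sigma_i(y)\big)G-\rd_x\big(d(v(x))G\big)=\delta(x-y),\qquad |G|\lesssim e^{-3k_0|x-y|} .
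\]
Define $K_j(x,y):=G(x,y)(\theta_ib)(y)$ and $\zeta(x):=\int G(x,y)w(y)\,dy$. Then
\[
\zeta_t+(\Lambda_j\zeta)_x-(d\,\zeta)_{xx}-w_x=\rd_t\int Gw\,dy+\rd_x\int\sigma_i(y)\,Gw\,dy .
\]
We substitute $y=x+r$ before differentiating. The right-hand side becomes
\begin{equation}\label{err}
\int\Big(G\,\big(w_t+(\sigma_iw)_y\big)+w\,\big(\rd_t+\sigma_i(y)(\rd_x+\rd_y)\big)G\Big)dy,
\end{equation}
where the integral is taken over the half-line that supports $G(x,\cdot)$.

Let $D$ be as in Lemma \ref{lem:good} at the point $(t,y)$. Since $\theta_ib$ is Lipschitz in $(v,\zz)$, that lemma gives
\[
|w_t+(\sigma_iw)_y|\lesssim|z_i||D(v,\zz)|+|\zz|\big(|Dz_i|+|z_i||\rd_y\sigma_i|\big)\lesssim(q+\rho)(y).
\]
From the formula for $G$, with $y'$ ranging between $x$ and $y$,
\[
\big|\big(\rd_t+\sigma_i(y)(\rd_x+\rd_y)\big)G\big|\lesssim|G|\,(1+|x-y|)\Big(\sup_{y'}|D(v,\zz)(y')|+|D\sigma_i(y)|\Big).
\]
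Since $|w|\lesssim|\zz||z_i|$, we can use Lemma \ref{lem:good} again. Thus \eqref{err} is bounded by
\[
C\int e^{-2k_0|x-y|}(q+\rho)(y)\,dy .
\]
Subtracting the equation for $\zeta$ from \eqref{zeq2}, we obtain \eqref{scalar} for $a_j=z_j-\zeta$.
\end{proof}

\subsection{Interaction estimates}
The next lemma contains weighted versions of the transversal and area estimates of \cite{BB}. The antisymmetric product in its proof is the classical device of \cite{KM}. Let
\[
\varpi_1(y):=\min(1,e^{k_1y}),\qquad \varpi_2(y):=\varpi_1(-y).
\]

\begin{lemma}\label{lem:int}
Let $a=(a_1,a_2)$ and $\hat a=(\hat a_1,\hat a_2)$ solve the equations \eqref{scalar} with the same coefficients, and with right-hand sides $E_j$ and $\hat E_j$. Let $\|\cdot\|_\infty$ and $\|\cdot\|_1$ denote the norms of $L^\infty_tL^1_x$ and $L^1_{t,x}$. Then $\|a_j\|_\infty\le\|a_j(0)\|_{L^1}+\|E_j\|_1$, and, for $j,l\in\{1,2\}$ and $|\dot\gamma|\le\e$,
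\begin{gather}
\int_0^T\!\!\iint e^{-k|x-y|}\big|a_j(x)\hat a_l(y)-\hat a_j(x)a_l(y)\big|\lesssim\|a\|_\infty\big(\|\hat a\|_\infty+\|\hat E\|_1\big)+\|\hat a\|_\infty\|E\|_1,\label{int1}\\
\int_0^T\!\!\int e^{-k_1|x-\gamma|}|a_j|\lesssim\|a_j(0)\|_{L^1}+\int_0^T\!\!\int\varpi_j(x-\gamma)|E_j| .\label{int2}
\end{gather}
\end{lemma}
\begin{proof}
By Kato's inequality, $|a_j|$ is a subsolution with source $|E_j|$. This gives the $L^1$ bound.

For \eqref{int2} with $j=1$, we test with $\Psi(x-\gamma(t))$, where $\Psi(y):=\int_{-\infty}^ye^{-k_1|y'|}dy'\lesssim\varpi_1(y)$. It suffices to note that
\[
(\Lambda_1-\dot\gamma)\Psi'+d\,\Psi''\le-\tfrac12c^\circ\,\Psi' .
\]
The case $j=2$ is symmetric.

For \eqref{int1} with $j\ne l$, we test the inequality for $|a_1(x)||\hat a_2(y)|$ with $\Psi(x-y)$, where now $\Psi'=e^{-k|\cdot|}$ and $\Psi(-\infty)=0$. Here
\[
\big(\Lambda_1(x)-\Lambda_2(y)\big)\Psi'+\big(d(v(x))+d(v(y))\big)\Psi''\le-c^\circ\,\Psi' .
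\]
The product $|\hat a_1(x)||a_2(y)|$ is treated in the same way.

For $j=l$, the function $\omega:=a_j(x)\hat a_j(y)-\hat a_j(x)a_j(y)$ solves
\[
\omega_t+(\Lambda_j(x)\omega)_x+(\Lambda_j(y)\omega)_y-(d(v(x))\omega)_{xx}-(d(v(y))\omega)_{yy}=\hat\omega ,
\]
where $\|\hat\omega\|_{L^1}\lesssim\|a\|_\infty\|\hat E\|_1+\|\hat a\|_\infty\|E\|_1$. We test the inequality for $|\omega|$ on $\{x<y\}$ with $\Psi(y-x)$, where $\Psi(r):=1-e^{-kr}$. No boundary term appears, because both $\omega$ and $\Psi$ vanish on the diagonal. For small $\e$,
\[
\big(\Lambda_j(y)-\Lambda_j(x)\big)\Psi'+\big(d(v(x))+d(v(y))\big)\Psi''\le-d^\circ k^2e^{-k(y-x)} .
\]
This proves \eqref{int1}.
\end{proof}

\subsection{Conclusion of the proof}
We apply Lemma \ref{lem:red} to $Z$, and also to $Z^1$ and $Z^2$. We denote the reduced variables by $a$, $a^1$ and $a^2$.

At each time, the map $(z_1,z_2)\mapsto(a_1,a_2)$ is the identity plus an integral operator with kernel $O(\e e^{-2k_0|x-y|})$. It is the same map for the three solutions. Its tensor square is close to the identity on $L^1(e^{-k|x-y|}dx\,dy)$. Hence $\|a\|_\infty$ is comparable to $\mathcal M$. Likewise, $\Jcal$ is comparable to the sum of the left-hand sides of \eqref{int1} with $\hat a=a^1,a^2$.

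Let $\Jcal_U$ be the sum of the quantities $\Jcal$ for the choices $Z=Z^1$ and $Z=Z^2$. For these choices, $\mathcal M+\Fcal\lesssim\e$ by \eqref{H}. By \eqref{qint} and \eqref{scalar}, the right-hand side of the equation for $a$ has $L^1$ norm $O(\Fcal+\Jcal+\e\mathcal M)$. For $a^\alpha$, this norm is $O(\e+\Jcal_U)$. Thus \eqref{int1} gives
\[
\Jcal\lesssim\mathcal M(\e+\Jcal_U)+\e(\Fcal+\Jcal+\mathcal M).
\]
Taking $Z=Z^1,Z^2$ first, we find $\Jcal_U\lesssim\e^2+\e\Jcal_U$, and so $\Jcal_U\lesssim\e^2$. For general $Z$, it follows that $\Jcal\lesssim\e(\mathcal M+\Fcal)$, and hence $\|e_j\|_{L^1_{t,x}}\lesssim\e(\mathcal M+\Fcal)$. The $L^1$ bound of Lemma \ref{lem:int} now gives
\[
\mathcal M\lesssim\Fcal,\qquad \|e_j\|_{L^1_{t,x}}\lesssim\e\Fcal .
\]

By \eqref{int2}, and since $k_1<2k_0$, we also have $\int_0^T\!\int e^{-k_1|x-\gamma|}|Z|\lesssim\Fcal$. Together with Lemma \ref{lem:par}, this proves \eqref{bulk1}. Finally, the same weighted integral of $z_j-a_j$ is $O(\e\Fcal)$, so \eqref{int2} yields \eqref{bulk2} and its mirror image. \qed

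\section{Proof of Proposition \ref{prop:lin}}\label{sec:lin}

\subsection{Linear decay near the phase boundary}
Let $\Pi_+$ be the spectral projection of $f'(v_g,0)$ for the eigenvalue $-c_+$. Let $\Pi_-$ be that of $f'(v_\ell,0)$ for the eigenvalue $c_-$. We write $\Pi=\Pi_\pm$ for $\pm y>0$, so that $\Pi Y$ is the incoming part of $Y$. Choose a smooth invertible matrix $\mathsf w(y)$ with
\[
\mathsf w(y)=e^{k|y|}\Pi+e^{-k|y|}(1-\Pi)\qquad\text{for }|y|\ge1 .
\]
Let $\Xcal$ be the Hilbert space with the norm $\|\mathsf wY\|_{L^2}$. At the equilibrium, the generator of \eqref{linY} is
\[
\Acal Y:=\Lcal_*Y-\langle\phi,V_*'\rangle U_*' .
\]

\begin{lemma}\label{lem:spec}
There is $c_0>0$ such that $\|e^{t\Acal}\|_{\Xcal\to\Xcal}\le Ce^{-c_0t}$ for all $t\ge0$.
\end{lemma}
\begin{proof}
The coefficients of $\Lcal_*$ tend to those of $\Lcal_\pm:=d_\pm\rd_y^2-f'(U^0_\pm)\rd_y$ at the rate $e^{-k_0|y|}$, and $k_0>2k$. So $\mathsf w\Acal\mathsf w^{-1}$ is a sectorial operator on $L^2$, with a scalar principal part. At $\pm\infty$ it is diagonal with constant coefficients, and its symbols have real part at most $d_\pm k^2-c_\pm k<0$. By the standard theory \cite[Chapter 5]{He}, it suffices to exclude eigenvalues $\lambda$ with $\operatorname{Re}\lambda\ge0$.

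Let $\Acal Y=\lambda Y$ with $Y=(\phi,\psi)\in\Xcal$, and put $m:=-\langle\phi,V_*'\rangle$. The incoming part of $Y$ decays exponentially. For $y>0$, the outgoing part solves $d_+z''-c_+z'-\lambda z=O(e^{-(k_0-k)y})$. One characteristic root has real part at least $c_+/d_+>k$, and is excluded by the weight. The other has negative real part if $\lambda\ne0$, and is zero if $\lambda=0$. The same holds for $y<0$. Hence $Y$ decays exponentially if $\lambda\ne0$. If $\lambda=0$, it has limits $Y_\pm$ with $\Pi_\pm Y_\pm=0$.

\step1 Let $\lambda\ne0$. Then $Y-(m/\lambda)U_*'=:(\tilde\phi,\tilde\psi)$ is a decaying solution of the eigenvalue equation for $\Lcal_*$. With $\omega:=\tilde\psi+(d(V_*)\tilde\phi)_y$, the form \eqref{vu} of the system gives
\[
\lambda\tilde\phi=\omega_y,\qquad \lambda\omega=\big(L_*\tilde\phi+2d(V_*)\omega_y\big)_y .
\]
Therefore,
\[
\operatorname{Re}\lambda\,\big(\|\omega\|_{L^2}^2+\langle L_*\tilde\phi,\tilde\phi\rangle\big)+2\int d(V_*)|\omega_y|^2dy=0 .
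\]
Since $L_*\ge0$, we get $\omega=0$ and $\tilde\phi=0$. Thus $Y=(m/\lambda)U_*'$, and $m\,(\lambda+\|V_*'\|_{L^2}^2)=0$. So $Y=0$.

\step2 Let $\lambda=0$, and put $\omega:=\psi+(d(V_*)\phi)_y$. Then $\omega_y=-mV_*'$, and $L_*\phi=J+2m\,d(V_*)V_*'$ for a constant $J$. Pairing with $V_*'$ gives
\[
J\Delta+m\Gamma=0 .
\]
At infinity, $c_\pm^2\phi_\pm=J$, and the condition $\Pi_\pm Y_\pm=0$ reads $\omega_\pm=\mp c_\pm\phi_\pm$. Hence
\[
m\Delta=\omega_--\omega_+=J\Big(\frac1{c_-}+\frac1{c_+}\Big).
\]
As $\Gamma>0$, these two relations force $m=J=0$. Then $\phi$ is a multiple of $V_*'$ and is orthogonal to $V_*'$. So $\phi=0$, $\omega=0$, and $Y=0$.
\end{proof}

\subsection{Estimates on the incoming waves}
Let $Y$ solve \eqref{linY}, and write $N=N(Y)$ and $N_0:=\|Y(0)\|_{W^{10,1}}$. In the original frame, the function $Z(t,x):=\chi(y)Y(t,y)$, with $y=x-\xi(t)$, solves $Z_t=\Lcal_{U^+}Z+F$, where
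\[
F=\chi(\Lcal_\Ucal-\Lcal_{U^+})Y+[\chi,\Lcal_{U^+}]Y-s\chi'Y-\chi\langle\phi,V_*'\rangle\,\Ucal_y .
\]
For $y\ge0$, the function $\Ucal-U^+$ and its derivatives are $O(e^{-k_0y})$. Hence $F=F'+F''$, where
\[
|\rd_x^mF'|\lesssim\mathbf 1_{\{y\ge0\}}e^{-(k_0-k)y}|Y|_9\quad(m\le6),\qquad F'':=-\chi\langle\phi,V_*'\rangle U^+_x .
\]
By \eqref{smoothY} and \eqref{reg}, we have $\|F'\|_{1,6}\lesssim N$ and $\|F''\|_{1,6}\lesssim\e N$.

We apply Proposition \ref{prop:bulk} with $\gamma=\xi+r$, and argue in the same way for $y<0$. Let $J_r:=\{r\le|y|\le r+1\}$. Note that $k_1<k_0-k$, and that $|\Pi Y|\lesssim|\ell_1\cdot Y|+\e|Y|$ for $y\ge1$. We obtain, for all $r\ge1$,
\begin{gather}
\sup_{t\le T}\|Y(t)\|_{L^1}+\int_0^T\|Y\|_{H^2(J_r)}\,dt\lesssim N,\label{Y1}\\
\int_0^T\|\Pi Y\|_{L^1(J_r)}\,dt\lesssim N_0+(e^{-k_1r}+\e)N.\notag
\end{gather}
On a unit interval, $\|z\|_{H^1}\lesssim\beta\|z\|_{H^2}+\beta^{-2}\|z\|_{L^1}$ for $0<\beta\le1$. Therefore,
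\begin{equation}\label{Y2}
\int_0^T\|\Pi Y\|_{H^1(J_r)}\,dt\lesssim\beta^{-2}N_0+\big(\beta+\beta^{-2}(e^{-k_1r}+\e)\big)N .
\end{equation}

\subsection{Conclusion of the proof}
Let $r_0$ be a large integer, and let $\chi_0(y):=\chi(|y|-r_0)$. The implicit constants below do not depend on $r_0$. We remove the incoming waves far from the phase boundary by setting $Y^\flat:=(1-\chi_0\Pi)Y$. Then $Y^\flat\in\Xcal$, and
\[
Y^\flat_t-\Acal Y^\flat=(1-\chi_0\Pi)(Y_t-\Acal Y)+[\Acal,\chi_0\Pi]Y .
\]

For any function $\Phi$, we have $\|(1-\chi_0\Pi)\Phi\|_\Xcal\lesssim e^{2kr_0}|\Phi|_0$. By \eqref{linY} and \eqref{reg}, $|Y_t-\Acal Y|_0\lesssim\e|Y|_2$. So the first term on the right has $\Xcal$-norm $O(\e e^{2kr_0}|Y|_2)$.

Since $\Pi_\pm$ commutes with $\Lcal_\pm$, the main part of the commutator is $[\Lcal_\pm,\chi_0]\Pi Y$, which is supported in $J_{r_0}$. The rest, including the rank-one part, carries a factor $e^{-k_0|y|}$ restricted to $|y|\ge r_0$. Hence
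\[
\|[\Acal,\chi_0\Pi]Y\|_\Xcal\lesssim e^{kr_0}\|\Pi Y\|_{H^1(J_{r_0})}+e^{-(k_0-2k)r_0}|Y|_2 .
\]
In addition,
\[
|Y|_0\lesssim\|Y^\flat\|_\Xcal+\sum_{r\ge r_0}e^{-kr}\|\Pi Y\|_{L^2(J_r)} .
\]

We now combine Duhamel's formula, Lemma \ref{lem:spec}, \eqref{smoothY} and \eqref{Y2} with $\beta=e^{-2kr_0}$. This gives
\[
N\lesssim e^{5kr_0}N_0+\Big(e^{-kr_0}+e^{-(k_0-2k)r_0}+e^{-(k_1-5k)r_0}+\e\,e^{5kr_0}\Big)N .
\]
Since $k_1>5k$, we can choose $r_0$ large and then $\e$ small, so that the last term is absorbed. Thus $N\lesssim N_0$, and \eqref{Y1} completes the proof. \qed

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}
We decrease $\delta_1$ finitely many times, so that all the data constructed below lie in the range of Theorem \ref{thm:main}.

\subsection{Compactness and the kinetic relation}
By \eqref{BV}--\eqref{Lip} and Helly's theorem, a subsequence of $U^\nu$ converges in $C([0,T];L^1_{loc})$ for every $T$. The limit $U=(v,u)$ satisfies $U(t)\in\Dcal(C\delta)$, and $u^\nu$ has the same limit as $h^\nu$. The viscous flux $\nu d(v^\nu)U_x^\nu$ is $O(\nu)$ in $L^1_x$, so $U$ solves \eqref{Euler}.

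For $\nu=1$, the form \eqref{vu} of the system gives
\[
\big(\tfrac12u^2+Q(v)+\tfrac12d^2v_x^2\big)_t-\big(uM[v]+2d\,uu_x+d^2v_xu_x\big)_x=-2d\,u_x^2 .
\]
By \eqref{est1}, all the terms inside the parentheses which contain a derivative are $O(\nu)$ in $L^1_x$ after scaling. This proves \eqref{entropy}.

By \eqref{est1}, the functions $s(t/\nu)=\dot\xi^\nu(t)$ and $g(t/\nu)$ have uniformly bounded variation. Along a further subsequence, they converge pointwise to functions $\bar s$ and $\bar g$, and $\xi^\nu\to\xi$ with $\dot\xi=\bar s$ a.e. After scaling, \eqref{decomp} and \eqref{est2} give
\[
\int_0^\infty\big|U^\nu(t,\xi^\nu(t)+y)-U^{s(t/\nu)}(y/\nu)-(0,g(t/\nu))\big|\,dt\le C\delta(\nu+|y|).
\]
Letting $\nu\to0$, we obtain
\[
\int_0^\infty\big|U(t,\xi(t)+y)-U_\pm^{\bar s(t)}-(0,\bar g(t))\big|\,dt\le C\delta|y|\qquad\text{for a.e. }\pm y>0 .
\]
Since $U(t)$ has bounded variation, it has one-sided limits at $\xi(t)$. Hence, for a.e. $t$,
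\begin{equation}\label{trace}
U(t,\xi(t)\pm)=U_\pm^{\dot\xi(t)}+(0,\bar g(t)).
\end{equation}
This contains \eqref{kinetic}, and proves part (1).

\subsection{The limit semigroups}
We first localize the stability estimate. Let $\nu=1$, and let $Z$ be the difference of two solutions of \eqref{par} that are bounded in $C^1$. An energy estimate gives
\[
\frac d{dt}\int e^{-2|x-x_1|}|Z|^2dx\le C\int e^{-2|x-x_1|}|Z|^2dx\qquad\text{for every }x_1 .
\]
After scaling, this gives a finite speed of propagation $\hat\lambda$ in the limit. Namely, if two such families have the same data on $[a,b]$, their difference tends to zero for $a+\hat\lambda t<x<b-\hat\lambda t$. We take $\hat\lambda$ larger than all the wave speeds.

Let $U$ and $\hat U$ be limits of two admissible families along the same sequence. Suppose that their initial phase boundaries are both in $(a,b)$, or both on the same side of $[a,b]$. Consider the data equal to $\hat U_0^\nu$ on $[a,b]$ and to $U_0^\nu$ outside $[a-\nu,b+\nu]$, joined by a smooth cutoff. They belong to $\Dcal^\nu(C\delta)$ for small $\nu$. Comparing the resulting solution with $U^\nu$ by \eqref{L1}, and with $\hat U^\nu$ by finite propagation, we get
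\begin{equation}\label{local}
\int_{a+\hat\lambda t}^{b-\hat\lambda t}|U-\hat U|(t,x)\,dx\le C\int_a^b|U-\hat U|(0,x)\,dx .
\end{equation}

Now take any sequence $\nu\to0$. We use a diagonal argument over a countable dense set of data, together with \eqref{local}. It gives a subsequence along which every admissible family converges to a limit $S_tU^0$ that depends only on $U^0$. The maps $S_t$ commute with translations and are uniformly Lipschitz in $L^1$. For $t>0$ and small $\nu$, Theorem \ref{thm:main2} gives $U^\nu(t)\in\Dcal^\nu(C\delta)$. Hence $S_{t'}S_t=S_{t+t'}$.

\subsection{Uniqueness of the limit}
Assume that $p''(v_\ell)p''(v_g)\ne0$, and let $S$ and $\hat S$ be the semigroups given by two subsequences. To prove part (2), it suffices to show that $S=\hat S$. We follow the local comparison argument of Bressan \cite[Chapter 9]{Br}. The map $t\mapsto S_{T-t}\hat S_tU^0$ is Lipschitz in $L^1$. It is therefore constant, provided that for a.e. $t$ the function $\bar U:=\hat S_tU^0$ satisfies
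\begin{equation}\label{tangent}
\|S_\tau\bar U-\hat S_\tau\bar U\|_{L^1}=o(\tau)\qquad\text{as }\tau\to0 .
\end{equation}

For a.e. $t$, the phase boundary of $\bar U$ satisfies \eqref{trace}. Also, every other jump satisfies the Rankine--Hugoniot condition and the entropy inequality; see \cite[Theorem 2.6]{Br}. By genuine nonlinearity, such a jump is a weak Lax shock. It has a traveling wave profile for \eqref{par}, whose total variation is bounded by a multiple of its strength \cite{MP}. Indeed, the scalar factor $d(v)$ only reparametrizes the profile for the identity viscosity matrix.

Fix such a time and $\beta>0$. Choose points $x_1<\dots<x_n$, including the phase boundary, such that $\bar U$ has variation $\beta_I\le\beta$ on each open interval $I$ of the complement.

\step1 We consider the cone $|x-x_l|\le\hat\lambda\tau$. Let $\bar U'$ be obtained from $\bar U$ by replacing it with the constants $\bar U(x_l\pm)$ on the two sides of a small neighborhood of $x_l$. We can approximate $\bar U'$ by admissible data which, near $x_l$, coincide with an exact traveling wave or with a constant. By finite propagation, both $S_\tau\bar U'$ and $\hat S_\tau\bar U'$ are equal in the cone to the same traveling jump, for small $\tau$. Applying \eqref{local} to each semigroup, we get
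\[
\int_{|x-x_l|\le\hat\lambda\tau}|S_\tau\bar U-\hat S_\tau\bar U|\,dx\lesssim\int_{|x-x_l|\le2\hat\lambda\tau}|\bar U-\bar U'|\,dx=o(\tau).
\]

\step2 Let $I(\tau)$ be the interval $I$ shortened by $\hat\lambda\tau$ at each finite end. Let $U_I$ be a value of $\bar U$ on $I$. We apply \eqref{local} to small translates of $\bar U$, and to data equal to $U_I$ on a bounded subinterval of $I$. For small $\tau$, this gives
\[
\TV\big(S_\tau\bar U;I(\tau)\big)+\|S_\tau\bar U-U_I\|_{L^\infty(I(\tau))}\lesssim\beta_I ,
\]
and the same bound holds for $\hat S$. Both trajectories are weak solutions of \eqref{Euler}. So their difference $Z$ solves $Z_\tau+f'(U_I)Z_x=m$ in this region, with $Z(0)=0$, where $m(\tau)$ is a measure of mass $O(\beta_I^2)$. Integrating along the characteristics of $f'(U_I)$, we find $\|Z(\tau)\|_{L^1(I(\tau))}\lesssim\tau\beta_I^2$.

\vspace{2mm}
Since $\sum_I\beta_I^2\lesssim\beta$, the two steps give $\limsup_{\tau\to0}\tau^{-1}\|S_\tau\bar U-\hat S_\tau\bar U\|_{L^1}\lesssim\beta$. As $\beta$ is arbitrary, \eqref{tangent} follows. Thus $S=\hat S$, the whole family converges, and the Lipschitz estimate follows from \eqref{local}. This completes the proof of Theorem \ref{thm:limit}. \qed

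\end{document}
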